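\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Level repulsion and localization]{Level Repulsion and Localization:\\
$\Sine_\beta$ Statistics Can Be Localized Exactly When $\beta\leq2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

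\begin{abstract}
We determine when random matrix eigenvalue statistics are compatible with Anderson localization.
For every $\beta\leq2$ and in every dimension, we construct a bounded lattice Schr\"odinger operator with
uniformly exponentially localized eigenfunctions whose local statistics are $\Sine_\beta$ throughout the
spectrum. This includes the GOE and the GUE. For $\beta>2$, which includes the GSE, we prove that
$\Sine_\beta$ statistics rule out exponential localization, whatever the potential.
\end{abstract}

\maketitle

\section{Introduction}

Local eigenvalue statistics are a standard test for Anderson localization. For potentials built from independent
random variables with a regular law, the test is backed by theorems: in the localized regime, the rescaled
eigenvalues of a large box form a Poisson process \cite{GK,Minami,Molchanov}. More broadly, the statistics of
random matrix theory are taken as evidence that states are extended; see \cite{SSSLS} or \cite[Ch.~17]{AW}.
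The reasoning is that eigenfunctions which live far apart have no way to make their eigenvalues repel. We ask
whether this inference is valid for a given operator: can a Schr\"odinger operator with exponentially localized
eigenfunctions have the local statistics of a random matrix? We will answer this in every dimension and for every
Dyson index $\beta$. Three definitions are needed.

\begin{definition}
The circular ensemble C$\beta$E${}_n$ consists of $n$ points on $\R/\Z$ with joint density proportional to
$\prod_{j<k}|e^{2\pi it_j}-e^{2\pi it_k}|^\beta$. Taking $t_j\in[-\frac12,\frac12)$, the process $\Sine_\beta$ is the limit in
distribution of $\sum_j\delta_{nt_j}$. It has intensity one. Its image under $t\mapsto t/s$, which has intensity $s$,
is denoted $\Sine_\beta(s)$.
\end{definition}

The limit exists by a theorem of Killip and Stoiciu \cite{KS}, and it agrees with the bulk limit of the Gaussian
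$\beta$ ensembles \cite{Nakano,VV}. Thus $\beta=1,2,4$ give the bulk statistics of the GOE, GUE and GSE.

Our operators are $H=\Delta+V$ on $\ell^2(\Z^d)$, where $\Delta u(x)$ is the sum of $u$ over the neighbours of $x$
and $V$ is bounded and real. Let $\Lambda_L=\{-L,\ldots,L\}^d$ and $n_L=(2L+1)^d$, and let $H_L$ be the restriction of $H$ to
$\ell^2(\Lambda_L)$. As usual for a single operator, statistics are gathered by varying the energy.

\begin{definition}\label{D:stat}
Let $S\subset\R$ be a bounded Borel set of positive measure. We say that $H$ has \emph{$\Sine_\beta$ statistics on $S$}
if there is a measurable $\rho:S\to(0,\infty)$ such that, with $E$ uniformly distributed on $S$,
$$
\xi_{L,E}=\sum_j\delta_{\rho(E)n_L(\lambda_j-E)}
$$
converges in distribution to $\Sine_\beta$ as $L\to\infty$. Here $\lambda_j$ are the eigenvalues of $H_L$.
\end{definition}

\begin{definition}\label{D:loc}
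We call $H$ \emph{exponentially localized} in an open interval $I$ if the range of $1_I(H)$ has an orthonormal basis
of eigenfunctions $\psi_j$ such that, for some $c>0$ and every $\eps>0$,
\begin{equation}\label{E:sule}
\sum_j|\psi_j(x)\psi_j(y)|\leq C_\eps e^{\eps|x|-c|x-y|}\qquad\text{for all }x,y\in\Z^d .
\end{equation}
We call $H$ \emph{uniformly localized} if $\ell^2(\Z^d)$ has an orthonormal basis of eigenfunctions $\psi_x$,
$x\in\Z^d$, with $|\psi_x(y)|\leq Ce^{-c|x-y|}$.
\end{definition}

The first notion is the semi-uniform localization that holds almost surely for the Anderson model at large disorder;
cf.\ \cite{dRJLS}. The second is much stronger and implies the first with $I=\R$.

To quantify delocalization, we write $G(z)=(H-z)^{-1}$ and set, for $r>0$,
\begin{equation}\label{E:P}
P_L(r)=\frac1{n_L}\sum_{x\in\Lambda_L}\frac\eta\pi\int_S\ \sum_{|y-x|>rL}\bigl|\langle\delta_y,G(E+i\eta)\delta_x\rangle\bigr|^2\,dE,
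\qquad\eta=\frac1{n_L}.
\end{equation}
Suppose a particle starts at a uniformly chosen site of $\Lambda_L$ and is observed at an exponential time of mean
$n_L/2$. By Plancherel's theorem, \eqref{E:P} with $S=\R$ is the probability that it has travelled further than $rL$.
In general $P_L(r)$ is the part of this probability carried by energies in $S$.

Our result is the following.

\begin{theorem}\label{T:main}
Let $d\geq1$.\\
(i) If $0<\beta\leq2$, there is a bounded potential for which $H$ is uniformly localized, the spectrum of $H$ is an
interval, and $H$ has $\Sine_\beta$ statistics on every Borel subset of the spectrum that has positive measure.\\
(ii) If $\beta>2$ and $H$ has $\Sine_\beta$ statistics on $S$, then $H$ is not exponentially localized in any open
interval containing $\overline S$. Indeed, there is $r>0$ such that
\begin{equation}\label{E:escape}
\liminf_{L\to\infty}L^{2d-2}P_L(r)>0 .
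\end{equation}
\end{theorem}

So GOE statistics, even at all energies, are consistent with the strongest form of localization. For $\beta>2$, on the
other hand, the test is correct with no assumption on how the potential was generated. The potentials in part (i) are
deterministic and are adapted to the cubes $\Lambda_L$. We do not claim that they are typical members of an ergodic
family, and they do not conflict with the theorems on independent potentials quoted above.

The closest earlier work concerns one-dimensional operators whose random coefficients decay at the critical rate.
These have $\Sine_\beta$ statistics; see \cite{KS} for CMV matrices and \cite{KN,KVV,Nakano} for Schr\"odinger
operators. Such models have pure point spectrum when $\beta<2$, but the eigenfunctions decay only like a power
\cite{BFS,KLS}. The power weakens as $\beta$ grows, which Breuer, Forrester and Smilansky \cite{BFS} interpret as a
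link between slow decay and strong repulsion. In another direction, rigid spacing does not force absolutely
continuous spectrum \cite{Breuer,BW}. We have not found in the literature an exponentially localized
Schr\"odinger operator with $\Sine_\beta$ statistics for any $\beta$, nor a result like part (ii).

Let us explain why $\beta=2$ appears. When the box of a localized operator is enlarged, new eigenvalues are added
but most of the old ones barely move. Hence the limiting process must be contained in a denser copy of itself. We prove
this in Section~\ref{S:Basic}. The theorem then turns on whether $\Sine_\beta$ can be nested inside $\Sine_\beta(s)$ for
all $s>1$.

Part (i) is proved in Section~\ref{S:High}. We first nest C$\beta$E${}_n$ inside C$\beta$E${}_{n+1}$ for $\beta\leq2$, by means
of a correlation inequality. The resulting points are then arranged on the lattice in such a way that P\"oschel's
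inverse spectral theorem \cite{Poschel} applies. For $\beta=2$ the inequality is due to Lyons \cite{Lyons}, and it is the
starting point of our proof. For $\beta=1$ and points on a line, it follows from \cite{BBL,Purbhoo}. For general
$\beta\leq2$, weaker inequalities follow from the theory of Lorentzian polynomials; see \cite{BH,Zhang}.

Part (ii) is proved in Section~\ref{S:Low}. If $\Sine_\beta$ could be nested, we could regard the extra points as
defects in its Gaussian fluctuation field. At density $\eps$, each defect has energy about $\frac\beta2\log\frac1\eps$ and
entropy about $\log\frac1\eps$, and for $\beta>2$ this leads to a contradiction. The comparison of energy with entropy
is of the kind made by Kosterlitz and Thouless \cite{KT}. Nesting also forces $t^2\rho_2(t)$ to be non-decreasing,
where $\rho_2$ is the pair correlation, so for $\beta>4$ its failure can alternatively be read off from the recent
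asymptotics of Assiotis \cite{Assiotis}.

\subsection*{Notation}
On $\Z^d$, $|x|$ is the supremum norm. We write $A\lesssim B$ for $A\leq CB$. The constant $C$ may depend on $d$, $\beta$ and
the test functions in use, but never on a parameter that is tending to infinity. Convergence of point processes is in
the vague topology. It is equivalent to convergence of the Laplace functionals $\E\exp\{-\xi(f)\}$ for non-negative
$f\in C^1_c(\R)$, where $\xi(f)=\int f\,d\xi$.

\section{The basic comparison}\label{S:Basic}

Throughout this section $S$ and $\rho$ are fixed, $\eta=1/n_L$, and $z=E+i\eta$. Given $f\in C^1_c(\R)$, we put
$$
f_{L,E}(\lambda)=f\bigl(\rho(E)n_L(\lambda-E)\bigr).
$$
We will compare the eigenvalues in a box with the local density of states of $H$, which is additive in the box.
Comparisons of this type go back to Minami \cite{Minami}.

\begin{prop}\label{P:compare}
Suppose that along some sequence of $L\to\infty$,
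\begin{equation}\label{E:slow}
L^{2d-2}P_L(r)\to0\qquad\text{for every }r>0 .
\end{equation}
Let $K=K(L)\leq L$ and $f\in C^1_c(\R)$. Then along that sequence,
$$
D(E):=\tr f_{L,E}(H_K)-\sum_{x\in\Lambda_K}\langle\delta_x,f_{L,E}(H)\delta_x\rangle\to0\qquad\text{in measure on }S .
$$
\end{prop}

\begin{proof}
Let $\phi_j$ be an orthonormal eigenbasis of $H_K$, extended by zero, with eigenvalues $\lambda_j$. Let $\mu_j$ be the
spectral measure of $H$ and $\phi_j$. The measure $m=\sum_j\mu_j\otimes\delta_{\lambda_j}$ on $\R^2$ has mass $n_K$, and
$$
D(E)=\int\bigl[f_{L,E}(\lambda')-f_{L,E}(\lambda)\bigr]\,dm(\lambda,\lambda').
$$
Put $a(\lambda)=\eta/(\lambda-z)$. In the variable $t=(\lambda-E)/\eta$,
$$
|a(\lambda)|=(1+t^2)^{-1/2}\quad\text{and}\quad|a(\lambda)-a(\lambda')|=|t-t'|\,|a(\lambda)|\,|a(\lambda')| .
$$
As $f$ is Lipschitz and compactly supported, it follows that
$$
|f_{L,E}(\lambda)-f_{L,E}(\lambda')|\leq C(E)\,|a(\lambda)-a(\lambda')|\,\bigl(|a(\lambda)|+|a(\lambda')|\bigr),
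$$
where $C(E)$ depends only on $f$ and $\rho(E)$. Since $\int_\R|a(\lambda)|^2\,dE=\pi\eta$, the Cauchy--Schwarz inequality gives
$$
\Bigl(\int_S\frac{|D(E)|}{C(E)}\,dE\Bigr)^2\leq4\pi\int_S\Omega(E)\,dE,\qquad\Omega(E):=\int|a(\lambda)-a(\lambda')|^2\,dm .
$$
It remains to show that $\int_S\Omega\to0$.

By its definition, $\Omega$ is the squared Hilbert--Schmidt norm of $a(H)-a(H_K)$, regarded as a map from $\ell^2(\Lambda_K)$ to
$\ell^2(\Z^d)$. Thus
$$
\Omega(E)=\eta^2\sum_{x\in\Lambda_K}\|u_x-v_x\|^2,\qquad u_x=G(z)\delta_x,\quad v_x=(H_K-z)^{-1}\delta_x .
$$
Fix $r>0$ and let $L\geq1/r$. There are $O(rL^d)$ sites in $\Lambda_K$ with $|x|>K-4rL$. As
$\int_\R\|u_x\|^2\,dE=\int_\R\|v_x\|^2\,dE=\pi/\eta$, these sites contribute $O(r)$ to $\int_S\Omega$.

For any other site $x$, choose $\chi:\Z^d\to[0,1]$ with Lipschitz constant $1/(rL)$ that equals $1$ for $|y-x|\leq2rL$
and $0$ for $|y-x|\geq3rL$. Then
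$$
(H_K-z)\chi u_x=(H-z)\chi u_x=\delta_x+[H,\chi]u_x .
$$
Let $\tilde u_x$ be the restriction of $u_x$ to $\{|y-x|>rL\}$. We have $\|(1-\chi)u_x\|\leq\|\tilde u_x\|$ and
$\|[H,\chi]u_x\|\leq\frac{2d}{rL}\|\tilde u_x\|$, and so $\|u_x-v_x\|\leq(1+\frac{2d}{\eta rL})\|\tilde u_x\|$. Altogether,
$$
\int_S\Omega(E)\,dE\leq\pi\Bigl(1+\frac{2d\,n_L}{rL}\Bigr)^2P_L(r)+O(r).
$$
Now let $L\to\infty$, using \eqref{E:slow}, and then let $r\downarrow0$.
\end{proof}

\begin{lemma}\label{L:loc}
If $H$ is exponentially localized in an open interval $I\supset\overline S$, then $P_L(r)=O(L^{-p})$ for all $r,p>0$.
\end{lemma}

\begin{proof}
Choose a smooth $\chi:\R\to[0,1]$, compactly supported in $I$ and equal to $1$ near $\overline S$. By \eqref{E:sule} with
$\eps=cr/2$,
$$
|\langle\delta_y,G(z)\chi(H)\delta_x\rangle|\lesssim n_Le^{-c|x-y|/2}\qquad\text{when }|x|\leq L,\ |x-y|>rL .
$$
Each derivative of $\lambda\mapsto(1-\chi(\lambda))/(\lambda-z)$ is bounded uniformly in $E\in S$ and $L$. By Jackson's
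theorem, this function is within $O(L^{-p})$ of a polynomial of degree at most $rL$ on $[-\|H\|,\|H\|]$. Such a
polynomial in $H$ has no matrix elements at distance greater than $rL$. As $p$ is arbitrary, the lemma follows.
\end{proof}

\begin{coro}\label{C:nest}
Suppose $H$ has $\Sine_\beta$ statistics on $S$ and \eqref{E:slow} holds along some sequence. Then for every $s>1$,
$\Sine_\beta$ and $\Sine_\beta(s)$ can be coupled so that the first is contained in the second.
\end{coro}

\begin{proof}
Take $K=\lfloor s^{-1/d}L\rfloor$, and let $\xi'_{L,E}$ be the image of $\xi_{K,E}$ under dilation by $n_L/n_K$. Then
$\xi'_{L,E}$ converges in distribution to $\Sine_\beta(1/s)$, and $\xi'_{L,E}(f)=\tr f_{L,E}(H_K)$. For $f\geq0$ the terms
$\langle\delta_x,f_{L,E}(H)\delta_x\rangle$ are non-negative. Applying Proposition~\ref{P:compare} to both $\Lambda_K$ and
$\Lambda_L$ therefore gives
$$
\xi'_{L,E}(f)\leq\xi_{L,E}(f)+o(1)\qquad\text{in probability.}
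$$
The pairs $(\xi'_{L,E},\xi_{L,E})$ are tight. Any subsequential limit is a coupling in which $\Sine_\beta(1/s)$ is contained
in $\Sine_\beta$. Rescaling proves the claim.
\end{proof}

\section{High temperature}\label{S:High}

In this section $0<\beta\leq2$, and our aim is part (i) of Theorem~\ref{T:main}. The first task is to nest the circular
ensembles. We will do this by allowing one particle to sit at the centre of the circle, so we need a correlation
inequality for points in the plane.

\begin{prop}\label{P:NA}
Given distinct $z_1,\ldots,z_N\in\C$, $h\in\R^N$ and $0\leq n\leq N$, let $A$ be a random $n$-element subset of
$\{1,\ldots,N\}$ with probability proportional to
$$
\prod_{i,j\in A,\ i<j}|z_i-z_j|^\beta\ \prod_{i\in A}e^{h_i}.
$$
If $F_1$ and $F_2$ are increasing functions of the intersections of $A$ with two disjoint sets of indices, then
$\Cov(F_1,F_2)\leq0$.
\end{prop}

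For $\beta=2$ this is the determinantal measure associated to the span of the vectors $(e^{h_i/2}z_i^k)_i$, $0\leq k<n$,
and the assertion is Lyons' theorem that such measures are negatively associated \cite[\S6]{Lyons}. We will reach
smaller $\beta$ by a maximum principle. One step, varying $h$ only in directions that preserve the mean of $F_1$, is in the
spirit of stochastic localization \cite{Eldan}.

\begin{proof}
We use induction on $N$. The cases $n=0$ and $n=N$ are trivial, so let $0<n<N$. Fix $F_1,F_2$, write $c(\beta,z,h)$ for
their covariance, and suppose that $c$ takes a positive value at some $\beta_0<2$. Put
$$
l_{ij}=\log|z_i-z_j|,\qquad W(z)=\sum_{i<j}(1+l_{ij}^2)^{1/2},\qquad\Theta=c-\eps e^{-M\beta}W(z),
$$
for $\beta\in[\beta_0,2]$. The constant $M$ will be large, depending only on $N$ and $\beta_0$. Given $M$, we take $\eps>0$ so
small that $\sup\Theta>0$.

\emph{The supremum is attained.} We may normalize $z_1=0$ and $h_1=0$. As $c$ is bounded, so is $W$ along a maximizing
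sequence. Hence we may assume that $\beta$ converges and that $z$ converges to a configuration of distinct points.

Suppose $h$ is unbounded. Along a subsequence, the order of the $h_i$ is fixed and, for some $k$, the gap between the $k$
largest and the rest tends to infinity. Exchanging an element of $A$ from the lower group for a vacant index from the
upper group multiplies the weight by a factor tending to infinity. So with probability tending to one, $A$ lies in the
upper group if $k\geq n$, and contains it if $k\leq n$. In either case there is an $i$ for which the probability of $i\in A$
tends to $0$ or $1$. Then $c$ differs by $o(1)$ from the covariance conditioned on $i\notin A$ or on $i\in A$. These
conditioned laws have the original form on $N-1$ indices. By induction $\limsup c\leq0$, which is impossible. Thus $h$ is
bounded and a maximum exists.

We work at this maximum from now on, and write $\eps'=\eps e^{-M\beta}$. There $c>0$, so $\beta<2$ by Lyons' theorem.
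Consequently $\partial_\beta\Theta\leq0$, that is,
\begin{equation}\label{E:beta}
-\partial_\beta c\geq M\eps'W .
\end{equation}

\emph{Variation of $h$.} Let $\sigma_i$ be the indicator of $i\in A$. Tilting the law of $A$ by $e^{tY}$ changes $c$ at the rate
$$
T(Y)=\E\bigl\{(F_1-\E F_1)(F_2-\E F_2)(Y-\E Y)\bigr\}.
$$
At the maximum, $T(\sigma_i)=0$. For $i\neq j$ put $c_{ij}=T(\sigma_i\sigma_j)$. Since
$\sum_{j\neq i}\sigma_i\sigma_j=(n-1)\sigma_i$, we have
\begin{equation}\label{E:rows}
\sum_{j\neq i}c_{ij}=0\quad\text{for each }i,\qquad\text{while}\qquad\partial_\beta c=\sum_{i<j}c_{ij}l_{ij}.
\end{equation}
Define the bilinear form $q(v,w)=\sum_{i\neq j}c_{ij}v_iw_j$, and let $Y_v=\sum v_i\sigma_i$. For $v\in\R^N$, the second
derivative of $c$ as $h$ moves in the direction $v$ is the joint cumulant of $F_1,F_2,Y_v,Y_v$. This equals
$$
T\bigl((Y_v-\E Y_v)^2\bigr)-2\Cov(F_1,Y_v)\Cov(F_2,Y_v).
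$$
The first term is $q(v,v)$, because $\sigma_i^2=\sigma_i$ and $T$ vanishes on affine functions of $\sigma$. As we are at a
maximum, $q(v,v)\leq0$ whenever $\Cov(F_1,Y_v)=0$.

Given $v\in\C^N$, choose $|\zeta|=1$ so that $w=\Re(\zeta v)$ satisfies $\Cov(F_1,Y_w)=0$. Then
$0\geq2q(w,w)=q(v,\bar v)+\Re\{\zeta^2q(v,v)\}$, and so
\begin{equation}\label{E:lorentz}
q(v,\bar v)\leq|q(v,v)|\qquad\text{for all }v\in\C^N .
\end{equation}

\emph{Variation of $z$.} The function $\Theta$ depends on $z$ through the $l_{ij}$, and
$$
b_{ij}:=\frac{\partial\Theta}{\partial l_{ij}}=\beta c_{ij}-\eps'p_{ij},\qquad p_{ij}=\frac{l_{ij}}{(1+l_{ij}^2)^{1/2}}\in[-1,1].
$$
Stationarity in $z_i$ says that $\sum_{j\neq i}b_{ij}/(z_i-z_j)=0$. We now take $v_i=1/(z_i-u)$ with $u\in\C$. From
$v_iv_j=(v_j-v_i)/(z_i-z_j)$ we get $\sum_{i\neq j}b_{ij}v_iv_j=0$, that is,
$$
\beta q(v,v)=\eps'\sum_{i\neq j}p_{ij}v_iv_j .
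$$
Multiplying by $u^2$, sending $u\to\infty$ and using \eqref{E:rows} shows that $\sum_{i\neq j}p_{ij}=0$. Let
$R=2\max|z_i-z_j|$ and recall that $z_1=0$. Treating $|u|<R$ and $|u|>R$ separately, we find
$$
\int_\C\bigl|v_iv_j-u^{-2}1_{|u|>R}\bigr|\,d^2u\lesssim1+\log\frac R{|z_i-z_j|}\lesssim W,
$$
with absolute constants. Therefore
\begin{equation}\label{E:upper}
\int_\C|q(v,v)|\,d^2u\leq C_N\beta_0^{-1}\eps'W .
\end{equation}

On the other hand, translating and rescaling $u$ shows that as $t\to\infty$,
$$
\int_{|u|<t}v_i\bar v_j\,d^2u=2\pi\log t-2\pi l_{ij}+C+o(1)
$$
with an absolute constant $C$. By \eqref{E:rows}, the integral of $q(v,\bar v)$ over $|u|<t$ thus converges to
$-4\pi\partial_\beta c$. Combining this with \eqref{E:beta}, \eqref{E:lorentz} and \eqref{E:upper} gives
$4\pi M\leq C_N/\beta_0$, which is false for $M$ large.
\end{proof}

\begin{coro}\label{C:seq}
There is a random sequence $X_1,X_2,\ldots$ in $\R/\Z$ such that $\{X_1,\ldots,X_n\}$ is C$\beta$E${}_n$ for every $n$.
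Moreover, the two-point correlation function of C$\beta$E${}_n$ is at most $n^2$, and
\begin{equation}\label{E:cov}
\Cov\Bigl(e^{-\sum_{j\leq n}f(X_j)},\ e^{-\sum_{j\leq n}g(X_j)}\Bigr)\leq0
\end{equation}
for continuous $f,g\geq0$ with disjoint supports.
\end{coro}

\begin{proof}
Consider the measure of Proposition~\ref{P:NA} with $h=0$ and $n$ particles on the $N$th roots of unity. By convergence of
Riemann sums, it tends weakly to C$\beta$E${}_n$ as $N\to\infty$. The proposition gives \eqref{E:cov} for this measure, and it
shows that two given sites are both occupied with probability at most $(n/N)^2$. Both facts pass to the limit.

Now add the site $0$ and use $n+1$ particles. All roots of unity are at distance one from $0$. Hence the particles on the
circle form the discrete ensemble with $n$ points if $0$ is occupied, and that with $n+1$ points if it is not. Taking $F_2$
to be the indicator that $0$ is occupied, we see that every increasing function has at least as large a mean under the
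second ensemble as under the first. By Strassen's theorem, the two can be coupled so that the first is contained in the
second. Inclusion is preserved by weak limits, so the same holds for C$\beta$E${}_n$ and C$\beta$E${}_{n+1}$. Composing these
couplings as a Markov chain in $n$ produces the sequence.
\end{proof}

Next we select one realization. Let $L_k=k^8$ and $N_k=n_{L_k}$, so that $N_k\geq k^8$ and $N_{k+1}/N_k\to1$.

\begin{lemma}\label{L:seq}
There are distinct points $t_1,t_2,\ldots$ in $(0,1)$ with the following properties.\\
(a) $\sup_{0\leq t\leq1}\bigl|\#\{j\leq N_k:t_j\leq t\}-N_kt\bigr|\lesssim N_k^{3/4}$.\\
(b) $|t_i-t_j|\gtrsim N_k^{-3}$ for $i<j\leq N_k$.\\
(c) If $E$ is uniform on a Borel subset of $[0,1]$ of positive measure, then $\sum_{j\leq N_k}\delta_{N_k(t_j-E)}$ converges in
distribution to $\Sine_\beta$ as $k\to\infty$.
\end{lemma}

\begin{proof}
We show that $t_j=X_j$ works almost surely, with constants depending on the realization.

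By Corollary~\ref{C:seq}, the count in (a) has variance at most $N_k$. Apply Chebyshev's inequality at
$\lceil N_k^{1/4}\rceil$ equally spaced values of $t$, and use monotonicity in between. This shows that the supremum exceeds
$2N_k^{3/4}$ with probability $O(N_k^{-1/4})=O(k^{-2})$. Likewise, the expected number of pairs at distance less than $N_k^{-3}$ is
$O(N_k^{-1})$. So (a) and (b) follow from the Borel--Cantelli lemma.

For (c), let $J\subset(0,1)$ be a compact interval and $0\leq f\in C_c(\R)$, and set
$$
Y_k=\int_J\exp\Bigl\{-\sum_{j\leq N_k}f\bigl(N_k(X_j-E)\bigr)\Bigr\}\,dE .
$$
By rotation invariance, $\E Y_k$ converges to $|J|$ times the Laplace functional of $\Sine_\beta$ at $f$. By \eqref{E:cov}, the
values of the integrand at $E$ and $E'$ have non-positive covariance unless $|E-E'|\lesssim1/N_k$. Hence $Y_k$ has variance
$O(1/N_k)$, and it converges almost surely to the same limit. We apply this to all $J$ with rational endpoints and to
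countably many $f$ that are $L^1$-dense among the admissible ones. Both $Y_k$ and its limit are $1$-Lipschitz functions of
$f\in L^1$, so convergence holds for all $f$. As the integrand is bounded by $1$, it extends from intervals to Borel sets.
\end{proof}

These points will be our eigenvalues. They must be assigned to lattice sites so that nearby sites do not resonate.

\begin{lemma}\label{L:distal}
The points $t_j$ can be rearranged as an array $(\omega_x)_{x\in\Z^d}$ so that
$\{\omega_x:x\in\Lambda_{L_k}\}=\{t_j:j\leq N_k\}$ for every $k$ and, for some $c,\tau>0$,
\begin{equation}\label{E:distal}
|\omega_x-\omega_y|\geq c|x-y|^{-\tau}\qquad\text{for all }x\neq y .
\end{equation}
\end{lemma}

\begin{proof}
We imitate a quasi-periodic array. Let $a=1/(d+1)$ and $\alpha=(2^a,2^{2a},\ldots,2^{da})$, and let $\vartheta_x$ be the fractional
part of $\alpha\cdot x$. For $x\neq0$ and $m\in\Z$, the number $\alpha\cdot x-m$ is a non-zero algebraic integer in a field of degree
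$d+1$. When $m$ is the nearest integer to $\alpha\cdot x$, its other conjugates are $O(|x|)$. Taking norms gives
\begin{equation}\label{E:dioph}
\dist(\alpha\cdot x,\Z)\gtrsim|x|^{-d},\qquad\text{and so}\qquad|\vartheta_x-\vartheta_y|\gtrsim|x-y|^{-d}.
\end{equation}

By the discrepancy of a finite family in $[0,1]$ we mean the uniform distance between its empirical distribution function
and that of the uniform law. The shell $B_k=\Lambda_{L_{k+1}}\setminus\Lambda_{L_k}$ is a disjoint union of segments parallel to the
first axis, each with at least $k^7$ sites. By the Erd\H{o}s--Tur\'an inequality and \eqref{E:dioph}, the $\vartheta_x$ on each
segment have discrepancy $O(m^{-1}+m^dk^{-7})$ for every integer $m\geq1$. Taking $m=\lceil k^a\rceil$, we see that
$\{\vartheta_x:x\in B_k\}$ has discrepancy $O(k^{-a})$. Moreover $|B_k|\gtrsim N_{k+1}/k$. So by Lemma~\ref{L:seq}(a),
$\{t_j:N_k<j\leq N_{k+1}\}$ has discrepancy $O(kN_k^{-1/4})=O(k^{-1})$.

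Assign these $t_j$ to the sites of $B_k$ so that $\omega_x$ and $\vartheta_x$ are ordered in the same way. On $\Lambda_{L_1}$ use any
assignment. In a family of $b$ points, the $i$th smallest differs from $i/b$ by at most the discrepancy. Hence
\begin{equation}\label{E:close}
|\omega_x-\vartheta_x|\lesssim(1+|x|)^{-a/8}.
\end{equation}

Now let $x\neq y$ and $R=\max(|x|,|y|)$, and let $C_1$ be large. If $R\geq C_1|x-y|^{8d/a}$, then $|x|,|y|\geq R/2$, and
\eqref{E:dioph} and \eqref{E:close} give $|\omega_x-\omega_y|\gtrsim|x-y|^{-d}$. Otherwise, Lemma~\ref{L:seq}(b) gives
$|\omega_x-\omega_y|\gtrsim R^{-3d}\gtrsim|x-y|^{-24d^2/a}$.
\end{proof}

The last ingredient is Theorem~A and Corollary~A of \cite{Poschel}, applied with the algebra $\ell^\infty(\Z^d)$ and a polynomial
approximation function. The uniformity of the eigenfunction bound is spelled out in \cite[\S\S4--5]{DG}.

\begin{theorem}[P\"oschel]\label{T:Poschel}
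Let $(\omega_x)_{x\in\Z^d}$ be a bounded real array obeying \eqref{E:distal}. For all sufficiently small $\eps>0$, there is a
bounded real $V$ such that $\Delta+V$ has an orthonormal basis of eigenfunctions $\psi_x$ with eigenvalues $\omega_x/\eps$ and
$|\psi_x(y)|\leq Ce^{-c'|x-y|}$. The constants $C,c'>0$ do not depend on $x$ or $y$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}(i)]
Let $H$ be the operator that Theorem~\ref{T:Poschel} associates to the array of Lemma~\ref{L:distal}. It is uniformly
localized, and its spectrum is $[0,1/\eps]$ because the $t_j$ are dense in $[0,1]$. Let $S$ be a Borel subset of the spectrum
of positive measure, and take $\rho\equiv\eps$.

By Lemma~\ref{L:loc}, condition \eqref{E:slow} holds along the full sequence. So Proposition~\ref{P:compare} with $K=L$ gives
$$
\xi_{L,E}(f)-\sum_{x\in\Z^d}\|1_{\Lambda_L}\psi_x\|^2\,f\bigl(n_L(\omega_x-\eps E)\bigr)\to0\qquad\text{in measure on }S .
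$$
Each function $E\mapsto f(n_L(\omega_x-\eps E))$ has $L^1$ norm $O(1/n_L)$, while by uniform localization
$$
\sum_x\bigl|\,\|1_{\Lambda_L}\psi_x\|^2-1_{\Lambda_L}(x)\bigr|\lesssim L^{d-1}.
$$
Thus we may replace $\|1_{\Lambda_L}\psi_x\|^2$ by $1_{\Lambda_L}(x)$, with an error that tends to zero in $L^1(dE)$. Choose $k$ with
$L_k\leq L<L_{k+1}$. As $n_L/N_k\to1$, we may in the same sense replace $\Lambda_L$ by $\Lambda_{L_k}$ and $n_L$ by $N_k$. Therefore
$$
\xi_{L,E}(f)-\sum_{j\leq N_k}f\bigl(N_k(t_j-\eps E)\bigr)\to0\qquad\text{in measure on }S,
$$
and Lemma~\ref{L:seq}(c) shows that $\xi_{L,E}$ converges in distribution to $\Sine_\beta$.
\end{proof}

\section{Low temperature}\label{S:Low}

We now show that the conclusion of Corollary~\ref{C:nest} is false for $\beta>2$. Apart from its intensity, all that we need
to know about $\Sine_\beta$ is its central limit theorem; see \cite[Theorem~1]{Leble} or \cite[Theorem~1.10]{Lambert}. Our
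convention is $\hat f(\theta)=\int f(t)e^{-i\theta t}\,dt$, and similarly for sequences.

\begin{theorem}[Lebl\'e, Lambert]\label{T:CLT}
Let $\xi$ be $\Sine_\beta$ and let $f\in C^\infty_c(\R)$ be real. As $R\to\infty$, the random variable $\sum_{t\in\xi}f(t/R)-R\int f$
converges in distribution to a centred Gaussian with variance
$$
\sigma^2(f)=\frac1{2\pi^2\beta}\int_\R|\theta|\,|\hat f(\theta)|^2\,d\theta .
$$
\end{theorem}

By linearity, the convergence holds jointly for finitely many test functions. Ours will come from a partition of unity.
Fix a smooth $\phi\geq0$, supported in $(-1,1)$, such that the translates $\phi_k=\phi(\cdot-k)$, $k\in\Z$, sum to one. Then
$\hat\phi(0)=1$, and $\hat\phi$ vanishes on $2\pi\Z\setminus\{0\}$.

Let $M$ be a large integer. We regard $f\in\R^M$ as a sequence on $\Z$ that vanishes outside $\{1,\ldots,M\}$, and define two
$M\times M$ symmetric matrices by
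$$
\langle f,\Gamma f\rangle=\sigma^2\Bigl(\sum_kf_k\phi_k\Bigr),\qquad\langle f,Df\rangle=\sum_{k\in\Z}(f_{k+1}-f_k)^2 .
$$
The matrix $D$ is positive definite. The \emph{energy} of $w\in\R^M$ is
\begin{equation}\label{E:energy}
\En(w)=\tfrac12\langle w,(\Gamma+D)^{-1}w\rangle=\sup_{f\in\R^M}\Bigl\{\langle w,f\rangle-\tfrac12\langle f,(\Gamma+D)f\rangle\Bigr\}.
\end{equation}
We write $\one=(1,\ldots,1)$, and $|\nu|=\sum\nu_k$ for $\nu\in\Z_{\geq0}^M$. Nesting has the following consequence, in which
$\Sine_\beta$ no longer appears.

\begin{lemma}\label{L:ineq}
Suppose $\Sine_\beta$ can be coupled inside $\Sine_\beta(s)$ for every $s>1$. Then for all $\eps>0$ and $M\geq2$,
\begin{equation}\label{E:ineq}
1\leq\sum_{\nu\in\Z_{\geq0}^M}\exp\Bigl\{\tfrac18(|\nu|+2)-\En(\nu-\eps\one)\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Couple $\xi\subset\xi'$ with intensities $1$ and $1+\eps/R$. For $1\leq k\leq M$, put
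$$
U_k=\sum_{t\in\xi}\phi_k(t/R)-R,\qquad U'_k=\sum_{t\in\xi'}\phi_k(t/R)-(R+\eps).
$$
For $0\leq k\leq M$, let $m_k$ be the number of points of $\xi'\setminus\xi$ in $[kR,(k+1)R)$, and let $a_k\in[0,m_k]$ be the sum of
$\phi_{k+1}(t/R)$ over these points. On $[k,k+1)$ we have $\phi_k+\phi_{k+1}=1$, and all other translates vanish. Therefore
\begin{equation}\label{E:defects}
U=U'+\eps\one-\sum_{k=0}^M\bigl[(m_k-a_k)e_k+a_ke_{k+1}\bigr],
\end{equation}
where $e_k$ is the standard basis of $\R^M$ and $e_0=e_{M+1}=0$. As $\E m_k=\eps$, all these variables are tight, and we may
pass to a joint limit along a sequence $R\to\infty$. In the limit \eqref{E:defects} still holds, with $m_k\in\Z_{\geq0}$ and
$0\leq a_k\leq m_k$. By Theorem~\ref{T:CLT}, each of $U$ and $U'$ is now a centred Gaussian vector with covariance $\Gamma$.

Let $\Phi(w)=\exp\{-\frac12\langle w,D^{-1}w\rangle\}$. Since $(f_{k+1}-f_k)^2\leq\langle f,Df\rangle$, the vector $w=e_{k+1}-e_k$ has
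$\langle w,D^{-1}w\rangle\leq1$. So if we evaluate $-2\log\Phi$ at the right-hand side of \eqref{E:defects}, we get a quadratic in $a_k$
whose leading coefficient lies in $[0,1]$. Replacing $a_k$ by the better of $\lfloor a_k\rfloor$ and $\lceil a_k\rceil$ increases it by
at most $\frac14$. We do this successively for each $k$ with $m_k>0$. The sum in \eqref{E:defects} then becomes a vector
$\nu\in\Z_{\geq0}^M$. Moreover $|\nu|\geq m_1+\cdots+m_{M-1}$, so there were at most $|\nu|+2$ replacements. Thus almost surely,
$$
\Phi(U)\leq\sum_{\nu\in\Z_{\geq0}^M}e^{(|\nu|+2)/8}\,\Phi(U'+\eps\one-\nu).
$$
Now $\Phi$ is a multiple of the Gaussian density with covariance $D$, so $\E\Phi(U'+w)=e^{-\En(w)}\,\E\Phi(U)$ for every $w$.
Taking expectations gives \eqref{E:ineq}.
\end{proof}

To contradict \eqref{E:ineq} we need two lower bounds on the energy. The first measures the cost of a defect. The second
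measures the cost of having too few of them and controls the sites near the ends. Let $J=\lfloor1/\eps\rfloor$, call $k$
\emph{inner} if $J\leq k\leq M+1-J$, and let $m$ be the sum of $\nu_k$ over the inner sites.

\begin{lemma}\label{L:energy}
Let $0<\kappa<1$. For all sufficiently small $\eps$, all $M>2J$ and all $\nu\in\Z_{\geq0}^M$,
\begin{align}
\En(\nu-\eps\one)&\geq m\Bigl[(1-\kappa)\tfrac\beta2\log\tfrac1\eps-C_\kappa\Bigr],\label{E:self}\\
\En(\nu-\eps\one)&\geq\kappa^{-1}(|\nu|-m)-m+\eps M-C_{\kappa,\eps}\sqrt M .\label{E:neutral}
\end{align}
The constant $C_\kappa$ does not depend on $\eps$, and neither constant depends on $M$ or $\nu$.
\end{lemma}

\begin{proof}
Periodizing the integral that defines $\sigma^2$, we have
$$
\langle f,(\Gamma+D)f\rangle=\int_{-\pi}^\pi Q(\theta)|\hat f(\theta)|^2\,\frac{d\theta}{2\pi},
$$
where
$$
Q(\theta)=\frac1{\pi\beta}\sum_{n\in\Z}|\theta+2\pi n|\,|\hat\phi(\theta+2\pi n)|^2+4\sin^2\tfrac\theta2 .
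$$
Recall that $|\hat\phi|\leq1$, and that $\hat\phi$ is a Schwartz function vanishing on $2\pi\Z\setminus\{0\}$. Hence
\begin{equation}\label{E:symbol}
Q(\theta)\leq\frac{|\theta|}{\pi\beta}+C\theta^2\qquad\text{for }|\theta|\leq\pi .
\end{equation}

For \eqref{E:neutral}, we use \eqref{E:energy} with $f_k=-1$ on the inner sites and $f_k=\kappa^{-1}$ on the other sites of
$\{1,\ldots,M\}$. Then
$$
\langle\nu-\eps\one,f\rangle\geq\kappa^{-1}(|\nu|-m)-m+\eps M-C_{\kappa,\eps}.
$$
By \eqref{E:symbol} and the Cauchy--Schwarz inequality,
$$
\langle f,(\Gamma+D)f\rangle\lesssim\langle f,f\rangle^{1/2}\langle f,Df\rangle^{1/2}\lesssim\kappa^{-2}\sqrt M .
$$
This proves \eqref{E:neutral}.

For \eqref{E:self} we need a truncated logarithm that is both non-negative and positive definite. As is common in the theory
of multiplicative chaos (cf.\ \cite{BM}), we build one from tent functions:
$$
g(k)=\beta\sum_{j=j_0}^J\frac1j\Bigl(1-\frac{|k|}j\Bigr)_+,\qquad
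\hat g(\theta)=\frac\beta{\sin^2(\theta/2)}\sum_{j=j_0}^J\frac{\sin^2(j\theta/2)}{j^2}.
$$
For $|\theta|\leq\pi$, we have $\sum_{j\geq1}j^{-2}\sin^2(j\theta/2)=\frac18|\theta|(2\pi-|\theta|)$. So the sum in the formula for $\hat g$ is at
most $\min\{\pi|\theta|/4,\ 1/(j_0-1)\}$. By \eqref{E:symbol}, the first of these bounds gives $Q\hat g\leq1+\kappa$ on some interval
$|\theta|\leq\theta_0$ independent of $j_0$ and $J$. The second gives the same for $\theta_0\leq|\theta|\leq\pi$, once $j_0$ is large in terms of
$\kappa$. Fix such a $j_0$, and let $\eps$ be so small that $J\geq j_0$. Then
$$
g\geq0,\qquad0\leq Q\hat g\leq1+\kappa,\qquad g(0)\geq\beta\log\tfrac1{\eps j_0},\qquad\sum_kg(k)\leq\frac\beta\eps .
$$

Let $\nu'$ be the restriction of $\nu$ to the inner sites, and take $f=g*\nu'$. This is supported in $\{1,\ldots,M\}$, since $g(k)=0$
for $|k|\geq J$. Put $B=\langle\nu',f\rangle$. As $g\geq0$ and $\nu_k^2\geq\nu_k$,
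$$
\langle\nu,f\rangle\geq B\geq m\,g(0),\qquad\text{while}\qquad\langle\eps\one,f\rangle\leq\beta m .
$$
By Parseval's identity, $\langle f,(\Gamma+D)f\rangle\leq(1+\kappa)B$. Now \eqref{E:energy} gives
$\En(\nu-\eps\one)\geq\frac12(1-\kappa)B-\beta m$, and \eqref{E:self} follows.
\end{proof}

\begin{prop}\label{P:no}
If $\beta>2$, there is an $s>1$ for which $\Sine_\beta$ cannot be coupled inside $\Sine_\beta(s)$.
\end{prop}

\begin{proof}
Choose $\kappa$ so that $b:=(1-\kappa)^2\beta/2>1$. Adding $1-\kappa$ times \eqref{E:self} to $\kappa$ times \eqref{E:neutral} yields
$$
\En(\nu-\eps\one)-\tfrac18|\nu|\geq m\bigl[b\log\tfrac1\eps-C\bigr]+\tfrac78(|\nu|-m)+\kappa\eps M-C_{\kappa,\eps}\sqrt M,
$$
with $C$ independent of $\eps$ and $M$. This bound is linear in $\nu$, so we can sum over each $\nu_k$ separately. For small $\eps$,
the right-hand side of \eqref{E:ineq} is therefore at most
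$$
e^{1/4}\,\bigl(1-e^{-7/8}\bigr)^{-2J}\,\bigl(1-e^C\eps^b\bigr)^{-M}\exp\bigl\{-\kappa\eps M+C_{\kappa,\eps}\sqrt M\bigr\}.
$$
As $b>1$, we can fix $\eps$ so small that $(1-e^C\eps^b)^{-1}\leq e^{\kappa\eps/2}$. The bound then tends to zero as $M\to\infty$. So
\eqref{E:ineq} fails, and Lemma~\ref{L:ineq} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(ii)]
Suppose \eqref{E:escape} fails for every $r>0$. Since $P_L(r)$ is non-increasing in $r$, a diagonal argument gives a single
sequence along which \eqref{E:slow} holds. Corollary~\ref{C:nest} then contradicts Proposition~\ref{P:no}. Thus
\eqref{E:escape} holds for some $r$, and by Lemma~\ref{L:loc}, $H$ is not exponentially localized in any open interval containing
$\overline S$.
\end{proof}

\noindent\textit{Remarks.} i) Averaging over the potential does not evade part (ii). If a random $H$ is almost surely exponentially
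localized near $\overline S$, then Proposition~\ref{P:compare} applies to almost every realization. The proof of
Corollary~\ref{C:nest} then goes through with the pair $(V,E)$ in place of $E$.

ii) Section~\ref{S:Basic} uses only that $H$ is bounded, self-adjoint and of finite range, so it applies equally to operators on
$\ell^2(\Z^d;\C^2)$. Corollary~\ref{C:nest} is also unaffected if every point of the limit is doubled. Hence part (ii) covers GSE
statistics in their usual setting of spin-orbit coupling with Kramers degeneracy.

\end{document}
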